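\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\R}{\mathbb R}

\title{Four Edge-Disjoint Spanning Trees Force a Thin Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spanning tree is $\varepsilon$-thin if it contains at most an $\varepsilon$ fraction of the edges of every cut. Two edge-disjoint spanning trees do not guarantee an $\varepsilon$-thin tree for any fixed $\varepsilon<1$. Goemans conjectured that three do, and the recent proof of the Strong Thin Tree Conjecture shows that some very large number does.

We show that four do. In particular, there is an $\varepsilon<1$ such that every $8$-edge-connected graph has an $\varepsilon$-thin tree. This follows from a sharp theorem. If $H$ has $k$ edge-disjoint spanning trees and $P$ is any connected graph on $V(H)$, then some spanning tree of $H$ has at most $(2/k+\eta)|\delta_H(S)|+C_\eta|\delta_P(S)|$ edges in each cut $\delta_H(S)$. The factor $2/k$ is optimal for every even $k$. The theorem also gives a short new proof of Goddyn's Thin Tree Conjecture.
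\end{abstract}

\section{Introduction}

All graphs are finite and may have parallel edges. For a nonempty proper subset $S$ of $V(G)$, the \emph{cut} $\delta_G(S)$ is the set of edges with exactly one end in $S$. This paper is about removing a spanning tree from a graph without using up any cut. The starting point is the following theorem.

\begin{thm}[Nash-Williams \cite{NW}, Tutte \cite{Tutte}]\label{thm:NW}
Every $2k$-edge-connected graph has $k$ edge-disjoint spanning trees.
\end{thm}

So a $4$-edge-connected graph has a spanning tree whose removal leaves an edge in every cut. It is much harder to leave a constant fraction of every cut.

\begin{definition}
A spanning tree $T$ of $G$ is \emph{$\varepsilon$-thin} if $|\delta_T(S)|\le\varepsilon|\delta_G(S)|$ for all $S$.
\end{definition}

How much connectivity is needed for an $\varepsilon$-thin tree, with $\varepsilon<1$ independent of the graph? For planar graphs the answer is known. Thomassen showed that $4$-edge-connectivity is not enough (see \cite{MP,Alghasi}), and so two edge-disjoint spanning trees are not enough either. Merker and Postle \cite{MP} treated $6$-edge-connected planar graphs. Mies and Moore closed the gap through their work on the Strong Nine Dragon Tree Conjecture.

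\begin{thm}[\cite{MM}]\label{thm:MM}
Planar graphs of edge-connectivity at least $5$ have $\frac45$-thin trees.
\end{thm}

These arguments use planar duality. For general graphs, Goemans proposed the following.

\begin{conj}[Goemans, see \cite{Alghasi,MM}]\label{conj:Goemans}
There is an $\varepsilon<1$ such that three edge-disjoint spanning trees in a graph guarantee an $\varepsilon$-thin tree.
\end{conj}

For a long time this was open with any constant in place of three. Goddyn's Thin Tree Conjecture asks for more: for every $\varepsilon>0$, sufficiently high edge-connectivity should give an $\varepsilon$-thin tree. It was widely studied because of its link to the asymmetric travelling salesman problem \cite{AGMOS}. It was proved for bounded genus \cite{OS} and for laminar families of cuts \cite{KO}, and Anari and Oveis Gharan \cite{AO1} obtained thinness $\operatorname{poly}(\log\log n)/k$ in $k$-edge-connected graphs on $n$ vertices. A recent preprint builds on their work and settles the strong form of the conjecture.

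\begin{thm}[OpenAI \cite{OpenAI}]\label{thm:OpenAI}
There is a constant $C$ such that every $k$-edge-connected graph has a $(C/k)$-thin tree.
\end{thm}

This says nothing when $k\le C$. No value of $C$ is given in \cite{OpenAI}, and one estimate in the proof assumes at least $2^{31}$ edge-disjoint spanning trees. Our main result brings the number down to four.

\begin{thm}\label{thm:four}
There is an $\varepsilon<1$ such that every graph with four edge-disjoint spanning trees has an $\varepsilon$-thin tree. In particular, every $8$-edge-connected graph has one.
\end{thm}

Thus the least number of trees that suffices is three or four. We fall one tree short of Conjecture~\ref{conj:Goemans}, which remains open.

Theorem~\ref{thm:four} follows from a more precise statement. A \emph{fractional spanning tree} of a graph is a convex combination of indicator vectors of its spanning trees. For weights $z$ on edges or on pairs of vertices, we write $z(\delta(S))$ for the total weight crossing $S$.

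\begin{thm}\label{thm:main}
For every $\eta>0$ there is a constant $C_\eta\ge1$ with the following property. Let $z$ be a fractional spanning tree of a graph $H$, and let $p$ be a fractional spanning tree of the complete graph on $V(H)$. Then $H$ has a spanning tree $T$ such that, for all $S$,
\[
|\delta_T(S)|\le 2z(\delta(S))+\eta|\delta_H(S)|+C_\eta\,p(\delta(S)).
\]
\end{thm}

Taking for $z$ the average of $k$ edge-disjoint trees gives the following.

\begin{corollary}\label{cor:k}
If $H$ has $k$ edge-disjoint spanning trees and $P$ is any connected graph on $V(H)$, then $H$ has a spanning tree $T$ with $|\delta_T(S)|\le(2/k+\eta)|\delta_H(S)|+C_\eta|\delta_P(S)|$ for all $S$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $P$ be one of four edge-disjoint spanning trees of $G$. Apply Corollary~\ref{cor:k} to $H=G-E(P)$ with $k=3$ and $\eta=1/12$. Rearranging gives
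\[
|\delta_T(S)|\le3\big(|\delta_H(S)|-|\delta_T(S)|\big)+4C_\eta|\delta_P(S)|\le4C_\eta\big(|\delta_G(S)|-|\delta_T(S)|\big).
\]
So we may take $\varepsilon=4C_\eta/(4C_\eta+1)$.
\end{proof}

Theorem~\ref{thm:main} has two further consequences. First, if both $z$ and $p$ are the average of $k$ edge-disjoint trees, then $T$ is $(\eta+(2+C_\eta)/k)$-thin. This reproves Goddyn's conjecture without using \cite{AO1} or \cite{OpenAI}, although not with the rate of Theorem~\ref{thm:OpenAI}. Second, a $5$-edge-connected graph has a fractional spanning tree with all weights at most $2/5$, by Theorem~\ref{thm:NW} applied after doubling every edge. Hence the ratio $\frac45$ of Theorem~\ref{thm:MM} holds in all $5$-edge-connected graphs, up to $\eta$ and the additive term.

The factor $2$ cannot be improved.

\begin{thm}\label{thm:sharp}
Let $k\ge2$ be even and let $\eta,C>0$. There are a graph $H$ with $k$ edge-disjoint spanning trees and a tree $P$ on $V(H)$ such that every spanning tree $T$ of $H$ satisfies $|\delta_T(S)|>(2/k-\eta)|\delta_H(S)|+C|\delta_P(S)|$ for some $S$.
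\end{thm}

\begin{proof}
Start $H$ with $k$ copies of each edge of the path $0,1,\dots,2^h$, and start $P$ with one copy. For each dyadic interval $I\subseteq[0,2^h]$ of length at least $2$, add a vertex $v_I$. In $H$, join $v_I$ to each end of $I$ by $k/2$ edges. In $P$, join it to the midpoint of $I$. Then $H$ has $k$ edge-disjoint spanning trees.

Given $T$, start from $I=[0,2^h]$. Some edge of $T$ joins $v_I$ to an end of $I$. Pass to the half of $I$ containing that end, and repeat until an interval $[i,i+1]$ is reached. Let $S$ consist of $0,\dots,i$ and all $v_I$ whose midpoint is at most $i$. Then $|\delta_P(S)|=1$, $|\delta_H(S)|=k+hk/2$ and $|\delta_T(S)|\ge h$. Now take $h$ large.
\end{proof}

The case $k=2$ shows why we stop at four trees: Conjecture~\ref{conj:Goemans} cannot be proved by setting aside an arbitrary one of the three trees.

The proof of Theorem~\ref{thm:main} has four steps.

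Step 1 replaces the family of all cuts by one metric. Put weights on the cuts, and let the distance between two vertices be the weight of the cuts separating them. We use a minimum spanning tree for this metric. By a fixed point argument, it suffices to bound its crossings on average over the cuts, provided the bound survives small changes of the weights. A fixed point over interpolated responses is also central to \cite{OpenAI}, where it is applied to matrices. Cut metrics and shortcut matrices were brought to this problem in \cite{AO1}.

Step 2 deals with ties between edges of nearly equal length. If many such edges have their ends in a few small balls, a Kadison--Singer type theorem breaks the ties evenly. We prove the version we need by the method of Marcus, Spielman and Srivastava \cite{MSS}, as extended to random spanning trees in \cite{AO2}.

Step 3 shows that the metric looks like a line at most places and scales. The exceptions cost a constant times the length of any tree on the vertex set, and this is the only use of $p$. The idea is that of Jones's travelling salesman theorem \cite{Jones}; see \cite{BM} for Banach spaces. We prove a coarse form of it directly.

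Step 4 handles the remaining edges, which lie sparsely along lines. Here we break ties arbitrarily and bound the number of tree edges in a cut by a rank. A line has two directions, and this is the source of the factor $2$.

Section~\ref{sec:reduce} carries out Step 1 and states the two lemmas on which the theorem rests. Section~\ref{sec:round} proves the first of them. Sections~\ref{sec:shorten}, \ref{sec:cycles} and \ref{sec:straight} contain the geometry, and Section~\ref{sec:define} combines these results to prove the second.

\section{Reducing the theorem to one metric}\label{sec:reduce}

From now on $H=(V,E)$ is connected, $|V|\ge2$ and $0<\eta\le1$. We fix
\[
\alpha=\eta/11,\qquad\kappa=12/\alpha^2,\qquad\beta=\alpha^3/1000.
\]
For an edge or pair $e=uv$, let $b_e=\mathbf 1_u-\mathbf 1_v\in\R^V$. For nonnegative weights $w$ on pairs, let $L_w=\sum_ew_eb_eb_e^\top$, so that $\mathbf 1_S^\top L_w\mathbf 1_S=w(\delta(S))$. We write $M\preceq M'$ if $M'-M$ is positive semidefinite.

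\begin{definition}
Let $\mathcal S$ be the family of nonempty proper subsets of $V$, and let $a\in\R_{>0}^{\mathcal S}$. For a function $F$ on $\mathcal S$, put $\langle F\rangle_a=\sum_Sa_SF(S)$. The \emph{cut metric} $d_a(u,v)$ is the sum of $a_S$ over the sets $S$ containing exactly one of $u$ and $v$.
\end{definition}

We omit the index $a$ when it is clear. We write $d(E')$ for the total length of an edge set $E'$, and $d(w)=\sum_ew_ed(e)$. Let $\tau_H$ and $\tau_V$ be the minimum lengths of spanning trees of $H$ and of the complete graph on $V$, respectively.

\begin{definition}
Given $d$ and $r_0>0$, let $r_j=(1+\alpha)^jr_0$ and $E_j=\{e\in E:r_j\le d(e)<r_{j+1}\}$ for $j\in\mathbb Z$. The \emph{clusters of level $j$} are the vertex sets of the components of $(V,\bigcup_{i<j}E_i)$. Let $H_j$ be obtained from $(V,E_j)$ by identifying each cluster to a vertex, which may create loops. For $Y\subseteq E_j$, let $\rk_j(Y)$ be the largest size of a forest of $H_j$ contained in $Y$.
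\end{definition}

The greedy algorithm gives the following.

\begin{obs}\label{obs:mst}
If $T$ is a minimum spanning tree of $H$, then $E(T)\cap E_j$ is a maximal forest of $H_j$ for every $j$. In particular, $\sum_jr_j\rk_j(E_j)\le\tau_H$.
\end{obs}

Here are the two main lemmas. The first is proved in the next section, and the second occupies the rest of the paper.

\begin{lemma}\label{lem:round}
Let $x$ be a convex combination of minimum spanning trees of $H$. Let $D$ be a symmetric matrix and let $v_e$, $e\in E$, be vectors with $v_ev_e^\top\preceq D$. Then some minimum spanning tree $T$ satisfies
\[
\sum_{e\in E(T)}v_ev_e^\top\preceq\sum_{e\in E}(x_e+\alpha)v_ev_e^\top+\kappa D.
\]
\end{lemma}

\begin{lemma}\label{lem:key}
There is a constant $C_0$, depending only on $\alpha$, with the following property. For every cut metric and every $r_0>0$ there are a set $Z\subseteq E$ and weights $w\ge0$ on pairs such that $b_eb_e^\top\preceq L_w$ for all $e\in Z$, and
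\[
\langle\varphi\rangle+\sum_jr_{j+1}\rk_j(Z\cap E_j)+\kappa\,d(w)\le2\tau_H+10\alpha\,d(E)+C_0\tau_V,
\]
where $\varphi(S)=\sum_j\rk_j\big((\delta_H(S)\cap E_j)\setminus Z\big)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemmas~\ref{lem:round} and \ref{lem:key}]
Put
\[
B(S)=2z(\delta(S))+10\alpha|\delta_H(S)|+C_0\,p(\delta(S)).
\]
For every $a$, the right side in Lemma~\ref{lem:key} is at most $\langle B\rangle_a$. Choose $\theta>0$ with $\theta\sum_SB(S)\le1$. Let $\mathcal A$ be the simplex of all $a$ with $a_S\ge\theta$ for all $S$ and $\sum_S(a_S-\theta)=1$. Let $\mathcal M(a)$ be the convex hull of the minimum spanning trees of $H$ for $d_a$.

For each $a\in\mathcal A$, choose $r_0$ so that no edge has length equal to any $r_j$, and take $Z,w,\varphi$ from Lemma~\ref{lem:key}. For all $a'$ in a neighbourhood of $a$, the sets $E_j$ are unchanged and the left side in Lemma~\ref{lem:key} is at most $\langle B\rangle_{a'}+1$. By Observation~\ref{obs:mst}, every minimum spanning tree $T$ for such an $a'$ satisfies
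\[
|\delta_T(S)\setminus Z|\le\varphi(S)\ \text{ for all }S,\qquad d_{a'}(E(T)\cap Z)\le\sum_jr_{j+1}\rk_j(Z\cap E_j).
\]
Cover $\mathcal A$ by finitely many of these neighbourhoods, and average the triples $(\varphi,\mathbf 1_Z,w)$ with a partition of unity subordinate to the cover. We obtain a continuous map $a\mapsto(\varphi^a,g^a,w^a)$ with $g^a\in[0,1]^E$. Define
\[
F_{a,x}(S)=\varphi^a(S)+\sum_{e\in\delta_H(S)}g^a_ex_e+\kappa\,w^a(\delta(S))-B(S).
\]
The following properties are preserved by averaging, so they hold for every $a\in\mathcal A$:
\begin{enumerate}
\item[(i)] $g_e^ab_eb_e^\top\preceq L_{w^a}$ for all $e\in E$;
\item[(ii)] $\sum_{e\in\delta_T(S)}(1-g_e^a)\le\varphi^a(S)$ for all $S$ and all minimum spanning trees $T$ for $d_a$;
\item[(iii)] $\langle F_{a,x}\rangle_a\le1$ for all $x\in\mathcal M(a)$.
\end{enumerate}

To each $a\in\mathcal A$ and fractional spanning tree $x$ of $H$, assign the set of pairs $(a',x')$ such that $a'$ maximizes $\langle F_{a,x}\rangle_{a'}$ over $\mathcal A$ and $x'\in\mathcal M(a)$. This correspondence has nonempty convex values and a closed graph. By Kakutani's theorem it has a fixed point $(a,x)$. By the maximality of $a$, property (iii) and the bound $F_{a,x}\ge-B$, we have
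\[
\max_SF_{a,x}(S)=\langle F_{a,x}\rangle_a-\theta\sum_SF_{a,x}(S)\le2.
\]
By (i), Lemma~\ref{lem:round} applies with $v_e=\sqrt{g^a_e}\,b_e$ and $D=L_{w^a}$. Evaluating its conclusion on $\mathbf 1_S$ and adding (ii) gives
\[
|\delta_T(S)|\le F_{a,x}(S)+B(S)+\alpha|\delta_H(S)|\le B(S)+\alpha|\delta_H(S)|+2.
\]
Since $p(\delta(S))\ge1$, the theorem holds with $C_\eta=C_0+2$.
\end{proof}

\section{Rounding a fractional tree}\label{sec:round}

In this section we prove Lemma~\ref{lem:round}. The main theorem of \cite{AO2} gives a useful bound only when all $x_e$ are small. We need arbitrary $x_e$, so we use a different barrier estimate.

A real polynomial is \emph{stable} if it has no zero whose coordinates all lie in the open upper half-plane. We use the following known facts.

\begin{enumerate}
\item[(F1)] If the matrices $A_e$ are positive semidefinite, then $\det(tI+\sum_e\xi_eA_e)$ is stable. Products and real translates of stable polynomials are stable. Substituting a real number for a variable, or applying $1-\partial_\xi\partial_\zeta$, gives a stable polynomial or zero \cite{BB}.
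\item[(F2)] If $c_0+c_1\xi+c_2\zeta+c_3\xi\zeta$ is stable, then $c_1c_2\ge c_0c_3$ \cite{Branden}.
\item[(F3)] For every fractional spanning tree $x$ there is a random spanning tree $\mathbf T$ with $\Pr[e\in\mathbf T]=x_e$ such that $\mathbb E\prod_{e\in\mathbf T}\zeta_e$ is stable. This is shown in \cite[Section 1.1]{AO2} for the relative interior of the spanning tree polytope, and it extends to the boundary by Hurwitz's theorem.
\item[(F4)] For such a $\mathbf T$ and any vectors $v_e$, the polynomial $q(t)=\mathbb E\det(tI-\sum_{e\in\mathbf T}v_ev_e^\top)$ is real-rooted. For some $T$ in the support of $\mathbf T$, the largest eigenvalue of $\sum_{e\in T}v_ev_e^\top$ is at most the largest root of $q$ \cite[Section 3]{AO2}.
\end{enumerate}

The \emph{orthant with corner $y$} is the set of points that are at least $y$ in every coordinate. If a multiaffine polynomial is positive on an orthant, then its partial derivatives of all orders are nonnegative there.

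\begin{lemma}\label{lem:barrier}
Let $f$ be multiaffine, stable and positive on an orthant. Suppose that two variables $\xi,\zeta$ have the values $-s,-h$ at the corner, where $s,h>0$ and $sh\le1$, and that at the corner
\begin{equation}\label{eq:barrier}
\frac{\partial_\xi\log f}{h}+\frac{\partial_\zeta\log f}{s}\le1.
\end{equation}
Then $\tilde f=(1-\partial_\xi\partial_\zeta)f|_{\xi=\zeta=0}$ is multiaffine, stable and positive on the corresponding orthant in the other variables. Moreover, $\partial_u\log\tilde f\le\partial_u\log f$ at the corner for each other variable $u$.
\end{lemma}

\begin{proof}
Let $f_0,\lambda,\nu,\chi$ be the functions of the other variables obtained from $f$, $\partial_\xi f/f$, $\partial_\zeta f/f$ and $\partial_\xi\partial_\zeta f/f$ by setting $\xi=-s$ and $\zeta=-h$. Then
\[
\tilde f=f_0\,\psi,\qquad\text{where }\psi=1+s\lambda+h\nu-(1-sh)\chi.
\]
On the orthant, (F2) shows that $0\le\chi\le\lambda\nu$ and that $\lambda$ and $\nu$ are nonincreasing in every variable. By \eqref{eq:barrier} we have $\lambda\nu\le sh/4\le1/4$ at the corner. Hence $\psi>0$ on the orthant, and $\tilde f$ is stable by (F1).

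It remains to show that $\partial_u\psi\le0$ at the corner. All quantities below are evaluated there. Put $\lambda'=-\partial_u\lambda\ge0$, $\nu'=-\partial_u\nu\ge0$ and $\chi'=-\partial_u\chi$. Move the corner to the origin, set all variables except $\xi,\zeta,u$ to zero, and scale $f$ to have constant term $1$. Then $f=f_1+uf_2$, where
\[
f_1=1+\lambda\xi+\nu\zeta+\chi\xi\zeta,\qquad f_2=cf_1-(\lambda'\xi+\nu'\zeta+\chi'\xi\zeta)
\]
for some constant $c$. For all real $y$ with $cy\ne1$, the polynomial $f_1-y(\lambda'\xi+\nu'\zeta+\chi'\xi\zeta)$ is a multiple of $f$ evaluated at $u=y/(1-cy)$, so it is stable. By (F2) and continuity,
\[
(\lambda-y\lambda')(\nu-y\nu')\ge\chi-y\chi'\qquad\text{for all }y\in\R.
\]
The discriminant gives $(\chi'-\lambda'\nu-\nu'\lambda)^2\le4\lambda'\nu'(\lambda\nu-\chi)\le4\lambda'\nu'\lambda\nu$. By Cauchy--Schwarz and \eqref{eq:barrier},
\[
\chi'\le\big(\sqrt{\lambda'\nu}+\sqrt{\nu'\lambda}\big)^2\le(s\lambda'+h\nu')\Big(\frac\nu s+\frac\lambda h\Big)\le s\lambda'+h\nu'.
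\]
Thus $\partial_u\psi=-s\lambda'-h\nu'+(1-sh)\chi'\le0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
There are finitely many trees, so by a limiting argument we may assume that $D$ is positive definite. Put $s_e=x_e+\alpha$ and $A_e=v_ev_e^\top$. After a change of basis we have $\sum_es_eA_e+\kappa D=I$. Take $\mathbf T$ from (F3). Its expected length is $\tau_H$, so every tree in its support is minimum. By (F4), it suffices to show that $q(t)>0$ for all $t\ge1$.

Fix $t\ge1$, and consider the multiaffine stable polynomial
\[
f=\det\Big(tI+\sum_e\xi_eA_e\Big)\cdot\mathbb E\prod_{e\in\mathbf T}(1+\zeta_e).
\]
The value of $\prod_e(1-\partial_{\xi_e}\partial_{\zeta_e})f$ at the origin is $q(t)$. Indeed, both equal the sum over $E'\subseteq E$ of $(-1)^{|E'|}\Pr[E'\subseteq\mathbf T]$ times the coefficient of $\prod_{e\in E'}\xi_e$ in the determinant.

Let $h=\alpha/4$, and take the corner $\xi_e=-s_e$, $\zeta_e=-h$. There the matrix in $f$ is at least $\kappa D$, so $f$ is positive on the orthant and $\partial_{\xi_e}\log f\le1/\kappa$ at the corner. All spanning trees have the same number of edges, so $\partial_{\zeta_e}\log f=x_e/(1-h)$ at the corner. For every $e$ we have $s_eh\le1$ and
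\[
\frac1{\kappa h}+\frac{x_e}{(1-h)s_e}\le\frac\alpha3+\frac1{(1-\alpha/4)(1+\alpha)}\le\frac\alpha3+\frac1{1+\alpha/2}\le1.
\]
We may therefore apply Lemma~\ref{lem:barrier} to each pair $\xi_e,\zeta_e$ in turn, since the logarithmic derivatives never increase. The final polynomial is the constant $q(t)$, which is thus positive.
\end{proof}

\section{Shortening trees}\label{sec:shorten}

For the rest of the paper we fix a cut metric $d=d_a$ and $r_0>0$. The map $v\mapsto(a_S\mathbf 1_S(v))_{S\in\mathcal S}$ embeds $(V,d)$ isometrically in $\R^{\mathcal S}$ with the $\ell_1$ norm, and we identify $V$ with its image. In this section we show that a tree in this space can be shortened wherever it does not look like a line.

A \emph{drawn tree} $\Gamma$ is a finite tree whose vertices are placed in the space and whose edges are drawn as segments. Its points include the interior points of edges. Intersections in the drawing are ignored, and edges of length zero are contracted. We write $|\Gamma|$ for its length, $d_\Gamma$ for distance along $\Gamma$, and $\|y-y'\|$ for the distance in the space between points $y,y'$ of $\Gamma$. For $X\subseteq V$, let $\ell_X(\rho)$ be the infimum of the lengths of drawn trees that pass within distance $\rho$ of every point of $X$. This is nonincreasing in $\rho$, and $\ell_V(0)\le\tau_V$.

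\begin{definition}
A point $o$ of $\Gamma$ is \emph{$(\rho,m)$-regular} if there is a real function $\pi$ on the set $\{y\in\Gamma:\|y-o\|\le m\rho\}$ such that, for all $y,y'$ in this set, both $\|y-y'\|$ and $d_\Gamma(y,y')$ differ from $|\pi(y)-\pi(y')|$ by at most $3\rho$.
\end{definition}

\begin{lemma}\label{lem:shorten}
Let $m$ be a positive integer, $K=74(m+2)$ and $\rho>0$. For every drawn tree $\Gamma$ there is a drawn tree $\Gamma'$ that passes within $K\rho$ of every point of $\Gamma$ and has the following property. The points of $\Gamma$ that are not $(\rho,m)$-regular can be covered by $N\ge0$ sets of $d_\Gamma$-diameter at most $3\rho$, where
\[
N\rho\le K(|\Gamma|-|\Gamma'|).
\]
\end{lemma}

\begin{proof}
If $\Gamma$ has $d_\Gamma$-diameter at most $2\rho$, then $\pi=0$ shows that all points are regular, and we take $\Gamma'=\Gamma$. Otherwise let $\Gamma_0$ be the set of midpoints of paths of length $2\rho$ in $\Gamma$. Any path ending at a point of $\Gamma_0$ can be extended by $\rho$ beyond that point. It follows that $\Gamma_0$ is a subtree, and that every $y\in\Gamma$ satisfies $d_\Gamma(y,y_0)\le\rho$, where $y_0$ is the point of $\Gamma_0$ nearest to $y$ along $\Gamma$. Let $n\ge2$ be the number of leaves of $\Gamma_0$. The extensions beyond the leaves are disjoint, so
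\begin{equation}\label{eq:leaves}
|\Gamma|-|\Gamma_0|\ge n\rho.
\end{equation}

Put $R=(m+2)\rho$. The branch points divide $\Gamma_0$ into at most $2n$ paths. Cut each of these into consecutive arcs of length $2R$ and at most one shorter remainder. An arc $Q$ is \emph{inner} if it has a neighbouring arc of length $2R$ on each side within its path. In that case let $\hat Q$ be the union of $Q$ and these two neighbours. At most $6n$ pieces are not inner arcs. An inner arc $Q$ is \emph{bent} if the ends of $\hat Q$ are at distance less than $6R-\rho$ in the space. It is \emph{touched} if there are $y_Q\in Q$ and $y'_Q\in\Gamma_0\setminus\hat Q$ with $\|y_Q-y'_Q\|\le R$. Let $n_b$ and $n_t$ be the numbers of bent and touched arcs.

Suppose that $o_0$ lies in an inner arc $Q$ that is neither bent nor touched. We claim that $o$ is regular. If $\|y-o\|\le m\rho$, then $\|y_0-o_0\|\le R$, so $y_0\in\hat Q$. Let $\pi(y)$ be the position of $y_0$ along $\hat Q$. As $Q$ is not bent, any two such points satisfy $\|y_0-y_0'\|\ge|\pi(y)-\pi(y')|-\rho$. Therefore
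\[
|\pi(y)-\pi(y')|-3\rho\le\|y-y'\|\le d_\Gamma(y,y')\le|\pi(y)-\pi(y')|+2\rho,
\]
as claimed. Divide every other piece into at most $2(m+2)$ subarcs of length at most $\rho$. The points $y$ with $y_0$ in a given subarc form a set of $d_\Gamma$-diameter at most $3\rho$. This gives a cover with
\begin{equation}\label{eq:cover}
N\le2(m+2)(6n+n_b+n_t).
\end{equation}

We now shorten $\Gamma_0$ in two ways. First, choose at least $n_b/3$ bent arcs whose sets $\hat Q$ have disjoint interiors, and replace each of these sets by the segment between its ends. This saves at least $n_b\rho/3$.

Second, consider the touched arcs. Say that $Q'\ne Q$ \emph{blocks} $Q$ if the interior of $\hat Q'$ meets the interior of $\hat Q$ or contains $y'_Q$. At most $4+3$ arcs block $Q$. Select each touched arc independently with probability $1/14$, and keep those not blocked by a selected arc. In some outcome at least $n_t/28$ arcs are kept. For each kept arc $Q$ in turn, add the segment $y_Qy'_Q$. The point $y'_Q$ is still present, and the interior of $\hat Q$ is still intact and free of branch points. So the new cycle contains one of the two neighbours of $Q$, and we delete the interior of that neighbour. The result is again a tree, and each step saves at least $R\ge\rho$.

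Both new trees pass within $\rho+3R\le K\rho$ of every point of $\Gamma$. Let $\Gamma'$ be the shorter one. With \eqref{eq:leaves} we get $|\Gamma|-|\Gamma'|\ge\rho\max\{n,n_b/3,n_t/28\}$, and the lemma follows from \eqref{eq:cover}.
\end{proof}

Our first application bounds the number of places where $V$ is not close to a line. It involves a constant $A\ge1$, which we choose in Section~\ref{sec:define}.

\begin{definition}
A set $W\subseteq V$ is \emph{straight at level $j$} if there is a function $\pi:W\to\R$ with
\[
\big|\,d(u,v)-|\pi(u)-\pi(v)|\,\big|\le5\beta r_j\qquad\text{for all }u,v\in W.
\]
A vertex is \emph{crooked at level $j$} if the set of vertices within distance $2Ar_j$ of it is not straight at level $j$.
\end{definition}

\begin{corollary}\label{cor:crooked}
Let $n_j$ be the largest size of a set of vertices that are crooked at level $j$ and have pairwise distances greater than $5\beta r_j$. Then $\sum_jr_jn_j\le C_1\tau_V$, where $C_1$ depends only on $\alpha$ and $A$.
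\end{corollary}

\begin{proof}
Let $\rho_j=\beta r_j$, $m=\lceil2A/\beta\rceil+2$ and $K=74(m+2)$, and choose an integer $J$ with $(1+\alpha)^J\ge K+1$. Let $\Gamma$ pass within $\rho_j$ of every vertex, and assign to each vertex a point of $\Gamma$ within distance $\rho_j$. If the point assigned to $v$ is $(\rho_j,m)$-regular, then $v$ is not crooked. Vertices at distance greater than $5\rho_j$ are assigned points at distance greater than $3\rho_j$. Hence $n_j\le N$ in Lemma~\ref{lem:shorten}. Taking the infimum over $\Gamma$ gives
\[
n_j\rho_j\le K\big(\ell_V(\rho_j)-\ell_V(\rho_{j+J})\big).
\]
The sum of the right side over all $j$ is at most $KJ\,\ell_V(0)\le KJ\tau_V$.
\end{proof}

\section{Bounding cycles through distant zones}\label{sec:cycles}

We will divide most of $E_j$ into zones that are far apart, and then treat the zones separately. A cycle of $H_j$ may pass through several zones, so their ranks need not add up exactly. Our second application of Lemma~\ref{lem:shorten} shows that the error is small.

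\begin{lemma}\label{lem:cycles}
There is a constant $\Lambda$, depending only on $\alpha$, with the following property. For each $j$, let $\mathcal Z_j$ be a family of disjoint subsets of $E_j$, called \emph{zones}, such that ends of edges in different zones are at distance greater than $\Lambda r_j$. Put
\[
q_j=\sum_{Y\in\mathcal Z_j}\rk_j(Y)-\rk_j\Big(\bigcup_{Y\in\mathcal Z_j}Y\Big).
\]
Then $\sum_jr_jq_j\le\alpha\tau_H$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge40$ and $J=\lceil\log_{1+\alpha}(24\Lambda)\rceil$. Put $\Theta_j=\sum_X\ell_X(r_j)$, where $X$ runs over the clusters of level $j$. Only finitely many $\Theta_j$ are nonzero.

Fix $j$, and write $r=r_j$ and $\rho=\Lambda r/10$. In $H_j$, choose a maximal forest $F_Y$ in each zone $Y$, and a maximal forest $F$ in $\bigcup_YF_Y$. Exactly $q_j$ edges of $\bigcup_YF_Y$ lie outside $F$; call them \emph{surplus}. Extend $F$ to a maximal forest of $H_j$, add maximal forests of $H_{j+1},\dots,H_{j+J-1}$, and call the result $F^*$.

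For each cluster $X$ of level $j$, take a drawn tree $\Gamma_X$ that passes within $r$ of every vertex of $X$, and assign to each such vertex a point of $\Gamma_X$ within distance $r$. The \emph{link} of an edge is the segment between the points assigned to its ends. Adding the links of $F^*$ produces one drawn tree $\Gamma$ for each cluster of level $j+J$. The total length of these trees is at most
\[
\sum_X|\Gamma_X|+3\sum_{i=j}^{j+J-1}r_{i+1}\rk_i(E_i).
\]
Apply Lemma~\ref{lem:shorten} to each $\Gamma$, with $m=1$ and $K=222$.

We first show that both ends $y,y'$ of the link of a surplus edge are irregular. They lie in the same tree $\Gamma$, and $\|y-y'\|\le4r\le\rho$. As each $F_Y$ is a forest, the path between them in $\Gamma$ uses a link from another zone. Hence $d_\Gamma(y,y')>(\Lambda-2)r>7\rho$. If $y$ or $y'$ were regular, we would have $d_\Gamma(y,y')\le\|y-y'\|+6\rho\le7\rho$.

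Next we show that the number of surplus edges belonging to $\Gamma$ is at most the number $N$ of covering sets. Otherwise, viewing these edges as joining covering sets, they contain a cycle $e_1,\dots,e_t$. Consecutive links on this cycle are joined by paths of length at most $3\rho$ in $\Gamma$. Since $3\rho+2r\le\Lambda r$, one zone $Y$ contains all the $e_i$ and all edges of $F$ whose links are used by these paths. Contracting each $\Gamma_X$ gives a closed walk in $F^*\cup\{e_1,\dots,e_t\}$ that uses each $e_i$ once, so the edges of the walk contain a cycle. The edges of $F^*\setminus F$ are bridges of this graph, because $F$ spans every surplus edge. Hence the cycle lies in the forest $F_Y$, a contradiction.

Each shortened tree passes within $r+222\rho\le r_{j+J}$ of every vertex of its cluster. Taking the infimum over the trees $\Gamma_X$, we obtain
\[
\frac{\Lambda}{10}\,r_jq_j\le222\Big(\Theta_j-\Theta_{j+J}+3\sum_{i=j}^{j+J-1}r_{i+1}\rk_i(E_i)\Big).
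\]
Summing over $j$ and using Observation~\ref{obs:mst} gives $\sum_jr_jq_j\le13320\,(J/\Lambda)\,\tau_H$. As $J$ grows only logarithmically with $\Lambda$, this is at most $\alpha\tau_H$ for large $\Lambda$.
\end{proof}

\section{Bounding cuts in straight zones}\label{sec:straight}

Call a set $Y\subseteq E_j$ \emph{straight} if the set of ends of its edges is straight at level $j$. In this section we bound the contribution of such sets to $\varphi$.

\begin{lemma}\label{lem:straight}
For each $j$, let $\mathcal Y_j$ be a family of disjoint straight subsets of $E_j$, with union $Y_j$, and put $\psi_j(S)=\rk_j(\delta_H(S)\cap Y_j)$. Then
\[
\sum_j\langle\psi_j\rangle\le\sum_jr_{j+1}\Big(\rk_j(E_j)-\rk_j(Y_j)+2\sum_{Y\in\mathcal Y_j}\rk_j(Y)\Big)+35\beta\,d(E).
\]
\end{lemma}

\begin{proof}
A set $S$ \emph{splits} $X$ if both $X\cap S$ and $X\setminus S$ are nonempty. The edges of $Y_j$ merge the clusters of level $j$ into larger sets, which we call \emph{groups}. Let $\sigma_j(S)$ and $\sigma'_j(S)$ be the numbers of clusters and groups that $S$ splits. Let $u_j(S)$ be the number of clusters that $S$ does not split but that contain an end of an edge of $\delta_H(S)\cap Y_j$. We claim that
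\begin{equation}\label{eq:rank}
\psi_j(S)\le\sigma_j(S)-\sigma'_j(S)+u_j(S).
\end{equation}
It suffices to check this within each group. If the group contains an edge of $\delta_H(S)\cap Y_j$, then it is split, and the rank of these edges is less than the number of clusters that they meet. If it contains no such edge, then it can be split only if one of its clusters is split. This proves \eqref{eq:rank}.

The clusters of level $j+1$ arise from the groups by $\rk_j(E_j)-\rk_j(Y_j)$ merges, each along an edge $e\in E_j$. A merge increases the number of split sets by at most one, and only if $e\in\delta_H(S)$. Hence
\[
\langle\sigma_{j+1}\rangle\le\langle\sigma'_j\rangle+r_{j+1}\big(\rk_j(E_j)-\rk_j(Y_j)\big).
\]
At low levels all clusters are single vertices and $\sigma_j=0$. So \eqref{eq:rank} telescopes to
\begin{equation}\label{eq:telescope}
\sum_j\langle\psi_j\rangle\le\sum_j\Big(r_{j+1}\big(\rk_j(E_j)-\rk_j(Y_j)\big)+\langle u_j\rangle\Big).
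\end{equation}

We now bound the contribution of one set $Y\in\mathcal Y_j$ to $\langle u_j\rangle$. Let $\pi$ show that $Y$ is straight, and put $\gamma=5\beta r_j$. Let $X$ be a cluster met by $Y$, and let $W$ be the set of all ends of the edges of $Y$ that meet $X$. Let $x^-,x^+$ minimize and maximize $\pi$ on $W\cap X$. Let $y^-,y^+$ do so on $W$, taking $y^\pm=x^\pm$ when possible.

Suppose that $S$ does not split $X$ but separates some $y\in W\setminus X$ from $X$. Then $S$ separates $y^+$ from $x^+$, or $y^-$ from $x^-$, or $y$ from both $y^-$ and $y^+$. For a given $y$, the sets of the last kind have total weight
\[
\tfrac12\big(d(y,y^-)+d(y,y^+)-d(y^-,y^+)\big)\le\tfrac32\gamma,
\]
and there are at most $2|Y|$ pairs $(X,y)$.

If $y^+\ne x^+$, then an edge of $Y$ joins $y^+$ to some $x\in X$, and $\pi(x)\le\pi(x^+)<\pi(y^+)$. Thus
\[
d(x^+,y^+)\le\pi(y^+)-\pi(x)+\gamma\le r_{j+1}+2\gamma.
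\]
In each component of the subgraph of $H_j$ formed by $Y$, a cluster with the largest value of $\pi(x^+)$ has $y^+=x^+$. So at most $\rk_j(Y)$ clusters have $y^+\ne x^+$. The same bounds hold for $y^-$ and $x^-$. The contribution of $Y$ is therefore at most
\[
2(r_{j+1}+2\gamma)\rk_j(Y)+3\gamma|Y|\le2r_{j+1}\rk_j(Y)+35\beta\,d(Y).
\]
Substituting this into \eqref{eq:telescope} proves the lemma.
\end{proof}

\section{Defining $Z$ and $w$}\label{sec:define}

We can now construct the objects of Lemma~\ref{lem:key}. Take $\Lambda$ from Lemma~\ref{lem:cycles}, and choose $\mu\ge1$ so large that
\[
A:=(\Lambda+2)(1+\log_{1+\alpha}\mu)\qquad\text{satisfies}\qquad\mu\ge2A/\beta^2.
\]
These constants depend only on $\alpha$.

\begin{definition}
A vertex is \emph{crowded at level $j$} if more than $\mu$ edges of $E_j$ have an end within distance $Ar_j$ of it. It is \emph{good at level $j$} if it is neither crooked nor crowded at that level.
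\end{definition}

The next lemma uses the ball-growing argument of Awerbuch \cite{Awerbuch}.

\begin{lemma}\label{lem:zones}
Each $E_j$ can be partitioned into a family $\mathcal Y_j$ of straight sets and two further sets $Z_j$ and $D_j$ such that:
\begin{itemize}
\item $|D_j|\le\alpha|E_j|$;
\item no edge of $Z_j$ has an end that is good at level $j$;
\item ends of edges in different members of $\mathcal Y_j\cup\{Z_j\}$ are at distance greater than $\Lambda r_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $U=E_j$. Suppose that some edge of $U$ has a good end $v$. Let $U_i$ be the set of edges of $U$ with an end within distance $i(\Lambda+2)r_j$ of $v$. As $U_0\ne\varnothing$ and $v$ is not crowded, there is an integer $0\le i\le\log_{1+\alpha}\mu$ with $|U_{i+1}|\le(1+\alpha)|U_i|$. The set $U_i$ is straight because $v$ is not crooked. The ends of its edges are at distance greater than $\Lambda r_j$ from those of $U\setminus U_{i+1}$, since all edges of $E_j$ are shorter than $2r_j$. Put $U_i$ in $\mathcal Y_j$, add the edges of $U_{i+1}\setminus U_i$ to $D_j$, remove $U_{i+1}$ from $U$, and repeat. When no edge of $U$ has a good end, let $Z_j=U$.
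\end{proof}

We put $Z=\bigcup_jZ_j$. The ends of its edges lie in few small balls, and this gives cheap weights $w$.

\begin{lemma}\label{lem:w}
There are weights $w\ge0$ on pairs such that $b_eb_e^\top\preceq L_w$ for all $e\in Z$, and $d(w)\le9C_1\tau_V+69\beta\,d(E)$.
\end{lemma}

\begin{proof}
Fix $j$ and write $r=r_j$. Let $N_j$ be a maximal set of ends of edges of $Z_j$ with pairwise distances greater than $10\beta r$. At most $n_j$ of its points are crooked, with $n_j$ as in Corollary~\ref{cor:crooked}. Let $N'_j$ be the set of the other points, which are all crowded.

The points of $N'_j$ within distance $Ar$ of a given vertex lie within $2Ar$ of each other, so they form a straight set. Their values of $\pi$ are more than $5\beta r$ apart and lie in an interval of length $2Ar+5\beta r$. Hence there are at most $A/\beta$ of them. Double counting gives $\mu|N'_j|\le2|E_j|A/\beta$, and so
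\[
|N_j|\le n_j+\beta|E_j|.
\]

For each end $u$ of an edge of $Z_j$, choose $\bar u\in N_j$ with $d(u,\bar u)\le10\beta r$. Let $\mathcal P$ be the set of pairs $\bar u\bar v$ with $uv\in Z_j$ and $\bar u\ne\bar v$. These pairs have length at most $3r$, and the vectors $b_f$, $f\in\mathcal P$, span a space of some dimension $t\le|N_j|$. Following Kiefer and Wolfowitz \cite{KW}, choose weights $c\ge0$ on $\mathcal P$ with total $t$ that maximize the determinant of $L_c$ on this space. The partial derivatives of $\log\det L_c$ are $b_f^\top L_c^{-1}b_f$. By optimality they attain their maximum whenever $c_f>0$, and $\sum_fc_fb_f^\top L_c^{-1}b_f=t$. So they are all at most $1$, that is, $b_fb_f^\top\preceq L_c$ for every $f\in\mathcal P$.

Obtain $w_j$ from $3c$ by adding, for every $uv\in Z_j$, weight $3$ to each of $u\bar u$ and $v\bar v$ (ignoring pairs with equal ends). Since $b_{uv}=b_{u\bar u}+b_{\bar u\bar v}+b_{\bar vv}$, Cauchy--Schwarz gives $b_{uv}b_{uv}^\top\preceq L_{w_j}$. Moreover,
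\[
d(w_j)\le9r|N_j|+60\beta r|Z_j|\le9r_jn_j+69\beta\,d(E_j).
\]
Take $w=\sum_jw_j$ and apply Corollary~\ref{cor:crooked}.
\end{proof}

It remains to add up the estimates.

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:key}}]
Take $Z$ and $w$ as above, and let $Y_j$ be the union of $\mathcal Y_j$. Apply Lemma~\ref{lem:cycles} to the zones $\mathcal Y_j\cup\{Z_j\}$. By the definition of $q_j$ and the subadditivity of rank,
\[
\sum_{Y\in\mathcal Y_j}\rk_j(Y)+\rk_j(Z_j)\le\rk_j(E_j)+q_j,\qquad\sum_{Y\in\mathcal Y_j}\rk_j(Y)-\rk_j(Y_j)\le q_j.
\]
The sets $D_j$ contribute at most $\sum_jd(D_j)\le2\alpha\,d(E)$ to $\langle\varphi\rangle$. So Lemma~\ref{lem:straight} and these two inequalities give
\begin{align*}
\langle\varphi\rangle+\sum_jr_{j+1}\rk_j(Z_j)
&\le2\sum_jr_{j+1}\big(\rk_j(E_j)+q_j\big)+(2\alpha+35\beta)\,d(E)\\
&\le2(1+\alpha)\tau_H+4\alpha\tau_H+3\alpha\,d(E)\\
&\le2\tau_H+9\alpha\,d(E).
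\end{align*}
Here the second line uses Observation~\ref{obs:mst} and Lemma~\ref{lem:cycles}, and the third uses $\tau_H\le d(E)$. Finally, $69\kappa\beta\le\alpha$, so Lemma~\ref{lem:w} gives $\kappa\,d(w)\le\alpha\,d(E)+9\kappa C_1\tau_V$. The lemma holds with $C_0=9\kappa C_1$.
\end{proof}

\end{document}
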